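\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Interpolation and positivity on $\ol{M}_{g,m}(X,\beta)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a maximal rank theorem for the evaluation maps of stable map spaces, for every smooth projective target $X$ and every genus $g$. Once the curves of a component pass through a number of general points depending only on $g$ and $\dim X$, the restricted tangent bundle is the only obstruction to interpolation. In genus zero, $2\dim X-2$ points suffice, and the normal bundle is a general quotient of the restricted tangent bundle. For $G/P$ of Picard number one we also show that, above an explicit degree, every genus zero Gromov--Witten invariant allowed by dimension is positive.
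\end{abstract}
\maketitle

\section*{Introduction}

The Chow ring of the space of stable maps $\ol{M}_{g,m}(X,\beta)$ is studied chiefly for its products of evaluation classes, which count curves subject to incidence conditions. For $\ol{M}_{0,m}(\PP^n,d)$ a presentation of the ring was found by A.~M.~Musta\c{t}\v{a} and A.~Musta\c{t}\v{a} in \cite{MM}. A presentation allows any one product to be computed, but it does not reveal in general which products are nonzero, that is, which enumerative problems have a solution. For point conditions this is the interpolation problem: through how many general points do the curves of a family pass?

Exact answers have been obtained one target at a time, by degeneration. Rational curves in $\PP^n$ are treated in \cite{Sa} and \cite{R1}, nonspecial curves in \cite{ALY}, and all Brill--Noether curves in \cite{LV}. There are results for general Fano hypersurfaces and complete intersections (\cite{CR}, \cite{R2}), and for rational curves in Grassmannians, beginning with \cite{CLV}. For an arbitrary target, \cite{PRT} and \cite{LR} describe the restricted tangent bundle of a general free rational curve up to a bounded error. That bundle governs the problem in which the pointed domain is fixed. The nonvanishing theorems of quantum Schubert calculus (\cite{FW}, \cite{Be}) also concern a fixed domain.

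Here we solve the problem with varying domain, for all targets and genera at once, in terms of the problem with fixed domain. Let $X$ be smooth and projective of dimension $n\geq 3$. Suppose that the curves of a component of the space of maps pass through $2n-2$ general points if $g=0$, or through $(2n(g+1))^3$ general points if $g>0$. Theorem \ref{main} states that for every $m$, \emph{either the curves pass through $m$ general points, or all the maps in a component of a general fiber of the evaluation map have the same pointed domain}. This gives an exact criterion for passing through $m$ points. In genus zero it determines the normal bundle (Corollary \ref{normal}). The bound $2n-2$ is optimal for $n=3$ and within a factor of two for all $n$.

Theorem \ref{slope} deduces a slope criterion for interpolation on any rationally connected variety. It holds, for instance, on every Fano manifold of Picard number one with semistable tangent bundle. Theorem \ref{positive} treats arbitrary Schubert conditions: on a homogeneous space $G/P$ of Picard number one and dimension $n$, \emph{every genus zero Gromov--Witten invariant of degree $d>3n(n^2+1)^2$ allowed by dimension is positive}. Our bounds leave out low degrees, so these results do not replace the complete lists of exceptions known for $\PP^n$.

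Section 1 recalls the deformation theory of evaluation maps. Section 2 contains the main observation. Along a fiber of a non-dominant evaluation map, the values of rational functions at the marked points stay in a fixed vector space of small dimension. In section 3 this is shown to make the fiber isotrivial. In genus zero the argument combines Kapranov's maps \cite{Ka} with the ideas of uniform position and of Mori's bend and break. Section 4 adds the Grauert--M\"ulich argument, in the form found in \cite{PRT} and \cite{LR}. Sections 5 and 6 deal with Schubert conditions. There the Grauert--M\"ulich argument is applied to curves with many cusps, and its error is removed by smoothing the cusps. The use of elementary modifications in this step is modelled on \cite{GHS} and \cite{ALY}.

\section{The evaluation maps of $M_{g,m}(X,\beta)$}

We work over $\CC$. In sections 1--4, $X$ is a smooth projective variety of dimension $n\geq 3$, and $\beta\neq 0$. Let $M_{g,m}(X,\beta)$ be the stack of stable maps with smooth domain. Write $c_1\beta=\int_\beta c_1(T_X)$ and
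$$v=c_1\beta+(n-3)(1-g).$$

\begin{definition}
Let $M$ be an irreducible component of $M_{g,0}(X,\beta)$ and let $M_m$ be its preimage in $M_{g,m}(X,\beta)$. We say that $M$ \emph{passes through $m$ points} if $ev\colon M_m\to X^m$ is dominant. We say that $M$ \emph{satisfies interpolation} if it passes through $\lfloor v/(n-1)\rfloor$ points, the largest number allowed by its expected dimension.
\end{definition}

The stack $M_m$ is irreducible, and $S_m$ acts on it. For $m\geq 3$ let $st\colon M_m\to M_{g,m}$ be the forgetful map. Given a point $(C,f,p_1,\dots,p_m)$, put $D=\sum p_i$ and $D_I=\sum_{i\in I}p_i$. The normal sheaf $N$ is the cokernel of $df$, so that
\begin{equation}\label{seq}
0\to T_C(-D)\to f^*T_X(-D)\to N(-D)\to 0
\end{equation}
is exact and $\chi(N(-D))=v-(n-1)m$.

\begin{lemma}\label{tangent}
Suppose that $M$ passes through $g+1$ points. Then $H^1(N)=0$ for general $f\in M$. At any point with $H^1(N)=0$ the stack $M_m$ is smooth, and:
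\begin{enumerate}
\item the kernel and cokernel of $d(ev)$ are $H^0(N(-D))$ and $H^1(N(-D))$;
\item taking residues at the $p_i$ identifies $\Hom(N,\omega_C(D))$ with the annihilator of the image of $d(ev)$ in $\bigoplus T^*_{f(p_i)}X$;
\item for $m\geq 3$, the restriction of $d(st)$ to $\ker d(ev)$ is the connecting map $\partial\colon H^0(N(-D))\to H^1(T_C(-D))$ of \eqref{seq}.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g+1$ general points on a general curve, $H^0(N)\to N|_D$ is surjective. A nonzero map $N\to\omega_C$ would make $H^0(\omega_C)\to\omega_C|_D$ surjective, which is impossible. Hence $H^1(N)=0$.

The tangent and obstruction spaces of $M_{g,m}(X,\beta)$ are $H^0$ and $H^1$ of the sheaf $f^*T_X/T_C(-D)$. Its $H^1$ equals $H^1(N)$, and it is an extension of $f^*T_X|_D$ by $N(-D)$. The statements follow from the long exact sequences and Serre duality.
\end{proof}

\section{The conormal variety of the image of an evaluation map}

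Suppose that $M$ passes through $g+1$ points, and let $m$ be the \emph{smallest} number of points through which it does not pass. Choose a dense $S_m$-invariant open set $U\subset M_m$ such that $H^1(N(-D+p_i))=0$ on $U$ for all $i$, and such that $ev$ is a submersion from $U$ onto a smooth locally closed subvariety $Y\subset X^m$.

Let $\Lambda$ be the conormal bundle of $Y$ with its zero section removed. It is smooth, irreducible and $S_m$-invariant. We write its points as $\xi=(y,A)$, with $y=(x_1,\dots,x_m)$ and $A=(A_1,\dots,A_m)$. By Lemma \ref{tangent}, at \emph{every} point of $U$ over $y$ the covector $A$ is the residue of a unique $\phi\in\Hom(N,\omega_C(D))$. Since $\Hom(N,\omega_C(D-p_i))=0$, every $A_i$ is nonzero.

\begin{definition}
Let $\{1,\dots,m\}=I\sqcup J$ with $I\neq\emptyset$. Consider the vectors in $T_\xi\Lambda$ such that
$$\dot x_j=0 \quad\text{and}\quad \dot A_j=t_jA_j \qquad\text{for all } j\in J,$$
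for some scalars $t_j$. Let $L_I(\xi)\subset\CC^J$ be the vector space of the tuples $(t_j)$ which occur.
\end{definition}

The space $L_I(\xi)$ is defined from $Y$ and $\xi$ alone, without choosing a curve through the points $x_i$.

\begin{proposition}\label{key}
We have $\dim L_I(\xi)\leq n|I|$. For every point $(C,f,p_1,\dots,p_m)$ of $U$ over $y$ and every $h\in H^0(C,\cO(D_I))$,
$$(h(p_j))_{j\in J}\in L_I(\xi).$$
In particular $L_I(\xi)$ contains the constant vector $\mathbf 1$.
\end{proposition}

\begin{proof}
Let $c$ be the codimension of $Y$. The vectors in the definition project to $T_yY\cap\bigoplus_{i\in I}T_{x_i}X$, with kernel of dimension at most $c$. Conormal vectors to $Y$ restrict injectively to $\bigoplus_{i\in I}T_{x_i}X$, so this intersection has dimension $n|I|-c$. This proves the bound.

Let $\phi$ have residue $A$ on the given curve, and for small $\epsilon$ set
$$\phi_\epsilon=\frac{\phi}{1-\epsilon h}.$$
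Take a coordinate $z$ centered at $p_i$, with $i\in I$, and write $\phi=\lambda(z)dz/z$ and $h=a(z)/z$ with $\lambda$, $a$ holomorphic. Then $\phi_\epsilon=\lambda(z)dz/(z-\epsilon a(z))$. It has one simple pole $p_i(\epsilon)$ near $p_i$, whose position and residue are holomorphic in $\epsilon$. Away from these discs $h$ is bounded. The only other poles of $\phi_\epsilon$ are therefore the $p_j$ with $j\in J$, with residues $A_j/(1-\epsilon h(p_j))$.

The map $f$, marked at the poles of $\phi_\epsilon$, still lies in $U$. By Lemma \ref{tangent} the residues of $\phi_\epsilon$ define an arc in $\Lambda$ through $\xi$. Its tangent vector has $\dot x_j=0$ and $\dot A_j=h(p_j)A_j$ for $j\in J$.
\end{proof}

\begin{lemma}\label{uniform}
For general $\xi$, a nonconstant vector in $L_I(\xi)$ takes no value more than $n|I|-1$ times.
\end{lemma}

\begin{proof}
The spaces $L_I(\xi)$ define a rational map from $\Lambda$ to the Grassmannian of $l$-planes in $\CC^J$, for some $l\leq n|I|$. This map commutes with the permutations of $J$. Some Pl\"ucker coordinate is generically nonzero. As $\Lambda$ is irreducible, all of them are. So a nonzero vector of $L_I(\xi)$ has at most $l-1$ zero entries. Now subtract multiples of $\mathbf 1$.
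\end{proof}

\section{The maximal rank theorem}

Set
$$\nu(0,n)=2n-2,\qquad \nu(g,n)=(2n(g+1))^3\quad\text{for } g\geq 1.$$

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n\geq 3$, and let $M$ be an irreducible component of $M_{g,0}(X,\beta)$ which passes through $\nu(g,n)$ points. Then for every $m\geq 3$, either $ev\colon M_m\to X^m$ is dominant, or $st$ is constant on the components of its general fibers.

Equivalently, at a general point of $M_m$ the map
$$H^1(T_C(-D))\to H^1(f^*T_X(-D))$$
has maximal rank, and
\begin{equation}\label{formula}
h^0(N(-D))=\max\{\,v-(n-1)m,\ h^0(f^*T_X(-D))\,\}.
\end{equation}
In particular $M$ passes through $m$ points if and only if
$$h^0(f^*T_X(-D))\leq v-(n-1)m.$$
\end{theorem}

\begin{proof}
By Lemma \ref{tangent} and \eqref{seq}, all the assertions follow once we show that $\partial=0$ at a general point whenever $ev$ is not dominant. We will twice use the following fact.
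\begin{itemize}
\item[$(*)$] Let $4\leq k\leq m$. A class in $H^1(T_C(-D))$ is zero if its image in $H^1(T_C(-D_K))$ is zero for every $K$ with $|K|=k$.
\end{itemize}
This is dual to the statement that a quadratic differential with simple poles along $D$ is a sum of such differentials with at most four poles each, which follows from Riemann--Roch.

By $(*)$ it suffices to treat the smallest $m$ for which $ev$ is not dominant. Thus $m>\nu(g,n)$ and we are in the setting of section 2. For $u\in U$, let $y=ev(u)$, and let $F$ be the component through $u$ of the fiber of $U$ over $y$. It is smooth, with tangent space $H^0(N(-D))$ at $u$.

\smallskip
\emph{Genus zero.} Take $u$ general and $\xi$ general over $y$, so that Lemma \ref{uniform} applies to every $I=\{i\}$. Suppose that $st|_F$ is not constant. Since $M_{0,m}$ is affine, the closure of $st(F)$ in $\ol{M}_{0,m}$ contains a reducible curve $C_0$. The dual tree of $C_0$ has at least two ends. So some end component $C_1$ carries at most $m/2$ markings. Let $p_i$ be one of them.

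On a smooth pointed rational curve, choose a function $h$ whose only pole is a simple pole at $p_i$. The vector $(h(p_j))_{j\neq i}$ defines a map $M_{0,m}\to\PP(\CC^J/\CC\mathbf 1)$. This is Kapranov's map \cite{Ka}. It extends to a morphism on $\ol{M}_{0,m}$, computed by contracting all components except the one containing $p_i$.

By Proposition \ref{key} it sends $st(F)$, and hence $C_0$, into $\PP(L_{\{i\}}(\xi)/\CC\mathbf 1)$. The image of $C_0$ is a nonconstant vector which takes a single value at all markings outside $C_1$. Lemma \ref{uniform} gives $m/2\leq n-1$, contrary to $m>2n-2$.

\smallskip
\emph{Positive genus.} Fix $I$ with $|I|=2g+2$ and put $k=n|I|$, so that $|J|>k^3-k$. For $|K|=2g+3$ let $\partial_K$ be the composite of $\partial$ with the map to $H^1(T_C(-D_K))$. By symmetry all the $\partial_K$ have the same generic rank. Shrink $U$ so that they have this rank throughout $U$. By $(*)$ it is enough to find one $u\in U$ and one $K$ with $\partial_K=0$.

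Choose $(C,f,(p_i)_{i\in I})$ general and a nonconstant $h\in H^0(\cO(D_I))$. Then choose the $p_j$, $j\in J$, so that the resulting point $u$ lies in $U$ and the numbers $h(p_j)$ are algebraically independent over $\QQ$. Fix $\xi$ over $y$ and put $L=L_I(\xi)$. Let
$$\mathbb A=\{\lambda\in L^*\ ;\ \lambda(\mathbf 1)=1\}.$$
This affine space has dimension at most $k-1$, and contains the coordinate functionals $\lambda_j$, $j\in J$.

Let $u'=(C',f',p')\in F$. A complete linear system of degree $2g+2$ embeds $C'$ as an intersection of quadrics \cite{SD}. Hence $C'\setminus D'_I$ is cut out by equations of degree at most two in the affine space of functionals on $H^0(\cO(D'_I))$ taking the value $1$ at $1$. Proposition \ref{key} gives a linear map $H^0(\cO(D'_I))\to L$. Its transpose is an affine map $\Phi_{u'}$ from $\mathbb A$ to that affine space, with $\Phi_{u'}(\lambda_j)=p'_j$. Thus all the $\lambda_j$ lie in
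$$Z=\{\lambda\in\mathbb A\ ;\ \Phi_{u'}(\lambda)\in C'\setminus D'_I\ \text{ for all } u'\in F\}.$$

The set $Z$ is the zero set of a vector space of polynomials of degree at most two, and so of $k$ general members of that space. The function $\hat h=h\circ\Phi_u$ is affine linear. Choose coordinates on $\mathbb A$, and let $\Bbbk\subset\CC$ be the algebraic closure of the field generated by the coefficients of $\hat h$ and of these $k$ polynomials. Then
$$\operatorname{trdeg}_\QQ\Bbbk\leq k\binom{k+1}{2}+k<|J|.$$
So $\hat h(\lambda_j)=h(p_j)\notin\Bbbk$ for some $j$. The components of $Z$ are defined over $\Bbbk$, so $\hat h$ is not constant on a component through $\lambda_j$. Choose an irreducible curve $\Gamma\subset Z$ through $\lambda_j$ on which $\hat h$ is not constant.

For all $u'\in F$ near $u$, the morphism $\Phi_{u'}\colon\Gamma\to C'\setminus D'_I$ is then nonconstant. The function field of $\Gamma$ has only countably many subfields of positive genus. In genus at least two this is the de Franchis--Severi theorem, and in genus one it holds because a Jacobian has countably many elliptic quotients. The points of $D'_I$ are images of points at infinity of $\Gamma$, and $p'_j$ is the image of $\lambda_j$. Hence the pointed curves $(C',(p'_i)_{i\in I},p'_j)$ fall into countably many isomorphism classes. They are therefore constant near $u$, and $\partial_{I\cup\{j\}}=0$ at $u$.
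\end{proof}

\begin{corollary}\label{normal}
Let $M$ be a component of $M_{0,0}(X,\beta)$ passing through $2n-2$ points. Then a general $f\in M$ is an immersion, and $N$ is isomorphic to the cokernel of a general map $\cO_{\PP^1}(2)\to f^*T_X$.
\end{corollary}

\begin{proof}
For large $m$, \eqref{formula} gives $h^0(N(-m))=0$, so $N$ has no torsion. For $m\geq 3$, the right side of \eqref{formula} is a lower bound for $h^0(Q(-m))$, for the cokernel $Q$ of any nonzero map $\cO(2)\to f^*T_X$. For $m\leq 2$ we have $H^1(N(-m))=0$. So $N$ minimizes all these numbers, and they determine the splitting type.
\end{proof}

\section{Interpolation on rationally connected varieties}

Let $f\colon\PP^1\to X$ have $f^*T_X=\bigoplus\cO(a_i)$, with $a_1\geq\dots\geq a_n$. It is \emph{free} if $a_n\geq 0$ and \emph{very free} if $a_n\geq 1$. A bundle on $\PP^1$ is \emph{balanced} if its degrees differ by at most one. For the class $\beta$ of a free curve put
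$$\mu_{\max}(\beta)=\max_{0\neq\cF\subset T_X}\frac{c_1(\cF)\cdot\beta}{\rk\cF}.$$
The tangent bundle is \emph{$\beta$-semistable} if $\mu_{\max}(\beta)=c_1\beta/n$.

We recall the construction underlying the Grauert--M\"ulich argument. Let $B$ be a smooth variety parametrizing maps $\PP^1\to X$, and let $\cE$ be a subbundle of the pullback of $T_X$ to $B\times\PP^1$. Fix $b\in B$, with map $f$. Let $\zeta(z)\in T_bB$ be a polynomial of degree at most $k$ in the coordinate $z$ of $\PP^1$. Suppose that the section $s_z\in H^0(f^*T_X)$ induced by $\zeta(z)$ vanishes at $z$. A section of $\cE$ can then be differentiated at $(b,z)$ along $\zeta(z)$, inside the fixed space $T_{f(z)}X$. This defines an $\cO$-linear map
\begin{equation}\label{delta}
\delta_\zeta\colon\cE_b\to(f^*T_X/\cE_b)(k).
\end{equation}

\begin{lemma}[cf.\ \cite{PRT}, \cite{LR}]\label{GM}
Let $M$ be a component of $M_{0,0}(X,\beta)$ such that $M_1\to X$ is dominant with irreducible general fiber. For general $f\in M$ we have $a_1\leq\mu_{\max}(\beta)+(n-1)/2$. If $T_X$ is $\beta$-semistable, then also $a_n\geq c_1\beta/n-(n-1)/2$.
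\end{lemma}

\begin{proof}
Suppose that $a_r-a_{r+1}\geq 2$, and let $\cE$ be the sum of the first $r$ summands. The sections vanishing at $z$ have the form $s_z(w)=(w-z)\sigma(w)$. Here $k=1$, so \eqref{delta} vanishes. Thus $\cE$ is constant on the general fiber of $M_1\to X$, and comes from a saturated subsheaf $\cF\subset T_X$. A general free curve avoids any given subset of codimension two \cite[II.3.7]{Ko}, so $c_1(\cF)\cdot\beta=a_1+\dots+a_r$.

The first bound follows by taking the least such $r$, or $\cF=T_X$ if there is none. In the semistable case there is no such $r$, which gives the second bound.
\end{proof}

\begin{theorem}\label{slope}
Let $X$ be smooth and projective, of dimension $n\geq 3$.
\begin{enumerate}
\item Let $M$ be as in Lemma \ref{GM}. If $T_X$ is $\beta$-semistable and $c_1\beta\geq n^3/2$, then a general curve of $M$ has balanced normal bundle.
\item Let $\beta$ be the class of a very free rational curve, and let $g\geq 0$. If
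$$\mu_{\max}(\beta)<\frac{c_1\beta}{n-1},$$
then for all sufficiently large and divisible $k$, some component of $M_{g,0}(X,k\beta)$ satisfies interpolation. If $\mu_{\max}(\beta)>c_1\beta/(n-1)$, then for large $k$ none does.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Lemma \ref{GM} and the bound on $c_1\beta$ give
$$a_n\geq 2n-3,\qquad a_1\leq\frac{c_1\beta}{n}+\frac{n-1}{2}\leq\frac{c_1\beta-2}{n-1}.$$
By the first inequality $M$ passes through $2n-2$ points. Suppose that $N$ is unbalanced, with largest degree $m$. Then $m$ exceeds the slope $(c_1\beta-2)/(n-1)$, and both $H^0$ and $H^1$ of $N(-m)$ are nonzero. By \eqref{formula}, $H^0(f^*T_X(-m))\neq 0$. So $a_1\geq m$, a contradiction.

(2) We first use a standard gluing construction. Take a component of very free curves of class $\beta$, and suppose that its curves through a general point $x$ form $e$ irreducible families. To a marked $\PP^1$ contracted to $x$, attach $t\geq 2$ general curves from each family. These stable maps form an irreducible family, invariant under monodromy in $x$, and $\ol{M}_{0,1}(X,te\beta)\to X$ is smooth along it. So they lie on a unique component of this space. Its general fiber over $X$ has a monodromy invariant component, and is therefore irreducible.

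A general member is very free. For large $t$, Lemma \ref{GM} shows that it has $a_1<te\,c_1\beta/(n-1)$. Compose it with a cover $C\to\PP^1$ of genus $g$ and large degree. The resulting map satisfies $H^1(f^*T_X(-D))=0$ when $\deg D=\nu(g,n)$, and $H^0(f^*T_X(-D))=0$ when $\deg D=\lfloor v/(n-1)\rfloor$. Both conditions are open, and Theorem \ref{main} applies.

For the converse, let $\cF$ attain $\mu_{\max}(\beta)$. Take a general curve of a dominant component of class $k\beta$, and let $m=\lfloor v/(n-1)\rfloor$. Then
$$h^0(N(-D))\geq h^0(f^*T_X(-D))\geq k\,c_1(\cF)\cdot\beta-(m+g-1)\rk\cF.$$
This grows linearly with $k$, whereas $\chi(N(-D))<n-1$. So $H^1(N(-D))\neq 0$ for large $k$.
\end{proof}

The inequality in (2) is weaker than semistability. It holds on every smooth Fano complete intersection of dimension at least three \cite{PW}, and on every K\"ahler--Einstein Fano manifold of Picard number one.

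\section{Covariant families of tangent subspaces of $G/P$}

From now on $X=G/P$, with $G$ simple and simply connected, $P$ a maximal parabolic subgroup, and $n=\dim X\geq 2$. Write $c_1(T_X)=\iota H$, where $H$ is the ample generator. Let $o\in X$ be the base point and let $V=T_oX$. To a Schubert variety $\Omega$ of codimension $c$ we attach a subspace $W\subset V$ of codimension $c$, such that the tangent spaces to the translates of the open cell of $\Omega$ are the spaces $gW$, $g\in G$.

There is a very free curve of degree at most $n$ on $X$. Indeed, a reduced word for the longest coset in the Weyl group gives a chain of at most $n$ lines, whose pair of ends lies in the open $G$-orbit of $X\times X$. All rational curves on $X$ are free, so the chain can be smoothed. The ends remain in the open orbit, which makes the smoothing very free.

\begin{definition}
A \emph{covariant} is a $P$-equivariant rational map $u\mapsto E(u)$ from $\PP(V)$ to a Grassmannian of subspaces of $V$, such that $u\in E(u)$ and $2\leq\dim E(u)\leq n-1$.
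\end{definition}

Let $s$ be the codimension of $E(u)$. The line $\det E(u)^\perp$ is spanned by a homogeneous polynomial map $\Pi\colon V\to\bigwedge^sV^*$, of some degree $j$, whose coefficients have no common factor. The tensor $\Pi$ is $P$-invariant up to a character. It therefore defines a $G$-invariant section of
$$\Sym^jT_X^*\otimes{\textstyle\bigwedge^s}T_X^*\otimes\cO(\ell H)$$
for some integer $\ell$. Restricting it to a very free curve of degree at most $n$ gives
\begin{equation}\label{jl}
\ell>0,\qquad j\leq n\ell.
\end{equation}
For a Schubert subspace $W$ and general $u\in V$, put
$$e(W)=\dim V/(E(u)+W)=\dim(E(u)^\perp\cap W^\perp).$$

\begin{lemma}\label{first}
If $e=e(W)$ is positive, then $e+1\leq\ell c/\iota$.
\end{lemma}

\begin{proof}
Expand $\Pi$ in a basis of $V^*$ extending a basis of $W^\perp$. We claim that every monomial has at least $e+1$ factors from $W^\perp$. Each has at least $e$ such factors in its exterior part. Suppose that one has exactly $e$ in all. Then for general $w\in W$ we have $\Pi(w)\neq 0$ and $\dim(E(w)^\perp\cap W^\perp)=e$. So near $w$ there is a holomorphic $\lambda(u)\in E(u)^\perp\cap W^\perp$ with $\lambda(w)\neq 0$. Differentiate the identity $\langle\lambda(u),u\rangle=0$ at $w$. The derivatives of $\lambda$ lie in $W^\perp$ and kill $w$, so we obtain $\lambda(w)=0$. This proves the claim.

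The quantum product of two Schubert classes is nonzero \cite{FW}, and it has nonnegative coefficients. So the $k$-th quantum power of $[\Omega]$ is nonzero, and contains a term of some degree $d'\leq kc/\iota$. By the splitting axiom and Kleiman transversality (see \cite{FP}), there is a map $f\colon\PP^1\to X$ of degree $d'$ sending $k$ fixed points into general translates of the open cell, at which these conditions are transverse. Let $T'\subset f^*T_X$ be the sheaf of sections tangent to those translates at the $k$ points. Transversality gives $H^1(T')=0$, so all summands of $T'$ have degree at least $-1$.

In a frame obtained by lifting $f$ locally to $G$, the tensor $\Pi$ has constant coefficients. By the claim it defines a nonzero map
$$(T')^{\otimes(j+s)}\to\cO(\ell d'-(e+1)k).$$
Hence $\ell kc/\iota-(e+1)k\geq-(j+s)$. Let $k$ tend to infinity.
\end{proof}

\begin{lemma}\label{second}
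If $c\geq 2$, then $e(W)\leq c-2$.
\end{lemma}

\begin{proof}
Otherwise $E(u)\subset gW+\CC u$ for general $u\in V$ and general $g\in P$. Fix a general $u$, and a plane $E_0\subset E(u)$ containing $u$. Then $E_0\cap gW\neq 0$ for general $g$.

By counting dimensions, for a general vector $u'\in V$ the set $\{g\in P\ ;\ u'\in gW\}$ has codimension at least $c$. As $u\in E_0$, this holds for all but finitely many lines of $E_0$. Together these lines account for a subset of $P$ of codimension at least $c-1>0$. So one of the remaining lines lies in $gW$ for every $g\in P$.

The nonzero $P$-module $\bigcap_{g\in P}gW$ defines an invariant distribution on $X$ which is tangent to the open cell of $\Omega$. Its iterated brackets are also tangent to the cell. But they span $T_X$, because $\operatorname{Lie}P$ is a maximal subalgebra. This is a contradiction.
\end{proof}

\begin{proposition}\label{estimate}
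For every covariant and every Schubert subspace $W$ of codimension $c\geq 2$,
$$e(W)\leq\frac{n^2}{n^2+1}\cdot\frac{\ell}{\iota}\,(c-1).$$
\end{proposition}

\begin{proof}
We may assume $e=e(W)>0$. By Lemmas \ref{first} and \ref{second},
$$\frac{\ell}{\iota}(c-1)\geq\frac{(e+1)(c-1)}{c}=e+\frac{c-1-e}{c}\geq e+\frac1c\geq e\Big(1+\frac1{n^2}\Big).\qedhere$$
\end{proof}

\section{Positivity of the Gromov--Witten invariants of $G/P$}

Fix Schubert varieties $\Omega_1,\dots,\Omega_m$ of codimensions $c_i\geq 2$, with subspaces $W_i$, satisfying the dimension constraint
\begin{equation}\label{dim}
\sum_i(c_i-1)=\iota d+n-3.
\end{equation}
Nothing is lost by omitting divisors, since inserting $H$ multiplies an invariant by $d$. The invariant
$$\langle\Omega_1,\dots,\Omega_m\rangle_d=\int_{\ol{M}_{0,m}(X,d)}\prod_i ev_i^*[\Omega_i]$$
is the number of pointed maps meeting general translates of the $\Omega_i$ \cite{FP}.

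\begin{definition}
Let $f\colon\PP^1\to X$ have degree $d$ and exactly $R$ critical points $r_a$, with $f''(r_a)\neq 0$. Choose distinct points $p_i$ and elements $g_i\in G$ such that $g_io=f(p_i)$ and $f'(p_i)\notin g_iW_i$. Let $T'\subset f^*T_X$ be the sheaf of sections whose value at each $p_i$ lies in $g_iW_i$. Let $N'$ be the quotient of $T'$ by the saturated line subbundle tangent to $f$.
\end{definition}

That subbundle has degree $2+R-m$. So $N'$ is a bundle of rank $n-1$, with $\chi(N')=-R$ by \eqref{dim}.

\begin{lemma}\label{cusps}
Suppose that for some such data $H^0(N')=0$ and $H^1(f^*T_X(-2R))=0$. Then $\langle\Omega_1,\dots,\Omega_m\rangle_d>0$.
\end{lemma}

\begin{proof}
The space $H^0(N'^*\otimes\omega_{\PP^1})$ has dimension $R$. A bundle on $\PP^1$ with a nonzero section has a section not vanishing at any given point. So we can choose successively nonzero vectors $w_a\in N'|_{r_a}$ such that no nonzero element of this space kills all the $w_a$.

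By the hypothesis on $H^1$ there is a deformation $f_t$ of $f$ such that $\partial_tf'_t(r_a)$ represents $w_a$ at $t=0$, for all $a$. Deform the $g_i$ so that $g_i(t)o=f_t(p_i)$. In a coordinate $z$ centered at $r_a$ we can write $f'_t(z)=zu+tw$. Here $u$ and $w$ are part of a local frame, and $w$ represents $w_a$ at the origin.

The covectors killing $f'_t$ form a free module, with basis $tu^*-zw^*$ and the remaining dual vectors. Thus $f_t$ is an immersion for small $t\neq 0$, and the bundles $N_t'^*$ specialize to the subsheaf of $N'^*$ of covectors killing the $w_a$. By semicontinuity $H^1(N'_t)=0$. Since $\chi(N'_t)=0$, also $H^0(N'_t)=0$.

The latter is the tangent space at $f_t$ to the space of pointed maps meeting the corresponding translates of the open cells. So $f_t$ is a transverse solution, and it persists for general translates.
\end{proof}

\begin{theorem}\label{positive}
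Let $X=G/P$ have Picard number one and dimension $n\geq 2$. If $d>3n(n^2+1)^2$, then
$$\langle\Omega_1,\dots,\Omega_m\rangle_d>0$$
for all Schubert varieties of codimensions at least two satisfying \eqref{dim}. In particular only finitely many such invariants of $X$ vanish.
\end{theorem}

\begin{proof}
Put $R=3n^2$. Compose a very free curve of degree at most $n$ with a general map $\PP^1\to\PP^1$ of degree $3R+1$, and select $R+1$ critical points $r_0,\dots,r_R$. Attach lines until the degree is $d$. On this nodal curve, the twist of $T_X$ by minus any divisor of degree $3R+2$ on the first component has no $H^1$. So we may smooth it while keeping the first order jets at the $r_a$ fixed \cite[II.7]{Ko}. We obtain a map $f_0$ of degree $d$, critical at $r_0,\dots,r_R$, with
\begin{equation}\label{free}
H^1(f_0^*T_X(-3R-2))=0.
\end{equation}
We may assume that $r_0=0$ and $f_0(0)=o$.

Consider the tuples $b=(f,(r_a)_{1\leq a\leq R},(p_i),(g_i))$ such that $f$ satisfies \eqref{free}, the points $r_a,p_i$ are distinct, $f'(r_a)=0$, and $g_io=f(p_i)$. They form a smooth variety. Let $B$ be its component through a point $b_0$ with map $f_0$. The group $G\times PGL_2$ acts on $B$.

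By \eqref{free}, the map $b\mapsto f'(z)\in T_X$ is a submersion for $z\neq r_1,\dots,r_R$, and so is each map $b\mapsto f''(r_a)$. Hence:
\begin{itemize}
\item[$(**)$] For general $b$, all the vectors $f'(z)$ with $z\neq r_1,\dots,r_R$, and all the $f''(r_a)$, avoid any given closed cone of codimension at least two in the total space of $T_X$.
\end{itemize}
In particular $N'$ is defined for general $b$. By Lemma \ref{cusps} it suffices to show that $H^0(N')=0$.

Suppose not. If consecutive degrees in the splitting of $N'$ differed by at most three, then $\chi(N')>-3n^2=-R$. So there is a gap of at least four. Let $\cQ'$ be the quotient of $N'$ by the summands above the gap. As $N'$ has negative slope,
\begin{equation}\label{negative}
\deg\cQ'<0.
\end{equation}
Let $\cE'$ be the kernel of $T'\to\cQ'$, let $\cE$ be its saturation in $f^*T_X$, and let $\cQ=f^*T_X/\cE$. These form families over a dense open subset of $B$.

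\begin{claim}
There is a covariant $E$ such that $\cE|_z=E(f'(z))$ for general $(b,z)$. Here $E$ is extended to $T_X$ by the action of $G$.
\end{claim}

We first show that $\cE|_z$ is locally constant on the fibers of $b\mapsto f'(z)$. A tangent vector to $B$ at a general $b$ consists of a section $s\in H^0(f^*T_X)$ and velocities of the $r_a$ and the $(p_i,g_i)$, subject to $s'(r_a)+\dot r_af''(r_a)=0$ and to $g_io=f(p_i)$. Call the first order jet of $s$ at $r_a$ \emph{admissible} if such an $\dot r_a$ exists. Lift each $s$ with admissible jets to the tangent vector which has $\dot p_i=0$, and has $\dot g_i$ equal to a fixed linear function of $s(p_i)$.

Consider three kinds of families $\zeta(z)\in T_bB$:
\begin{itemize}
\item $(z-p_i)\eta$, where $\eta$ moves only the pair $(p_i,g_i)$;
\item the lifts of $s_z(w)=(w-z)^2\sigma(w)$, where $\sigma\in H^0(f^*T_X(-2))$ vanishes doubly at every $r_a$;
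\item the lifts of $s_z(w)=(w-z)^2(2w+z-3r_a)\sigma(w)$, where $\sigma\in H^0(f^*T_X(-3))$ has an admissible jet at $r_a$ and vanishes doubly at the other critical points.
\end{itemize}
In the last case the cubic factor equals $(z-r_a)^3$ modulo $(w-r_a)^2$, so the jets of $s_z$ are admissible. By \eqref{free}, for general $z$ these vectors span the kernel of the differential of $b\mapsto f'(z)$.

Each family has degree at most three in $z$, and $\zeta(p_i)$ does not move $(p_i,g_i)$. So differentiation along $\zeta$ preserves $T'$, and \eqref{delta} restricts to a map $\cE'\to\cQ'(3)$. This map kills the tangent line of $f$, because $s_z$ vanishes doubly at $z$. It therefore factors through the summands of $N'$ above the gap, and so it is zero. This proves local constancy.

By $PGL_2$-equivariance we may take $z=0$. The locus $B_o\subset B$ where $f(0)=o$ is irreducible, since $P$ is connected. The map $B_o\to V$, $b\mapsto f'(0)$, is a submersion at $b_0$ and sends $b_0$ to the origin. So near $b_0$ we have $\cE|_0=E(f'(0))$, where $E$ is meromorphic on a neighborhood of $0\in V$. Rescaling the coordinate on $\PP^1$ shows that $E$ is homogeneous of degree zero. Thus $E$ is a rational map on $\PP(V)$. The identity extends to all of $B_o$, and $E$ is $P$-equivariant. The claim follows.

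The zero locus of the tensor $\Pi$ of $E$ has codimension at least two in $T_X$. The saturated tangent line in $f^*T_X$ has degree $R+2$, and by $(**)$ the tensor $\Pi$ vanishes nowhere on it. Hence $\deg\cQ=\ell d-j(R+2)$. The vectors $g_i^{-1}f'(p_i)$ are general in $V$, so $\cQ/\cQ'$ has length $\sum e(W_i)$. By Proposition \ref{estimate}, \eqref{jl} and \eqref{dim},
\begin{align*}
\deg\cQ'&\geq\ell d-n\ell(R+2)-\frac{n^2}{n^2+1}\,\ell\,(d+n)\\
&\geq\ell\Big(\frac{d}{n^2+1}-3n(n^2+1)\Big)>0.
\end{align*}
This contradicts \eqref{negative}.
\end{proof}

\begin{example}
Rational normal curves of degree $n-1$ in $\PP^n$ pass through $n$ points, and have
$$f^*T_X=\cO(n)^{n-1}\oplus\cO(n-1),\qquad N=\cO(n+1)^{n-2}\oplus\cO(n-1).$$
Formula \eqref{formula} fails for $m=n+1$. So $\nu(0,n)$ cannot be lowered below $n+1$, and $\nu(0,3)=4$ is optimal. For $n=3$ this says that no conic passes through four general points of $\PP^3$. Thus exceptions do occur in low degree in Theorem \ref{positive}.
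\end{example}

\begin{example}
Let $X=(\PP^1)^n$ with $n\geq 3$, and let $\beta=(d_1,\dots,d_n)$ with all $d_i\geq n-1$. By Theorem \ref{main}, rational curves of class $\beta$ pass through $m\geq 3$ general points exactly when
$$\sum_i\max\{0,\ m-1-2d_i\}\leq m-3.$$
For $n=3$, the invariant with $d_1+d_2+d_3$ point insertions is therefore positive exactly when the $d_i$ satisfy the strict triangle inequalities. So Theorem \ref{positive} does not extend as stated to higher Picard number.
\end{example}

\begin{remark}
Characteristic zero is needed in Theorem \ref{main}. In characteristic two, general rational curves of arbitrarily large degree in $\PP^n$ can have unbalanced normal bundle \cite{LV}. We do not know the optimal value of $\nu(g,n)$ for $(g,n)\neq(0,3)$, and we have not determined the finite lists of exceptions in Theorem \ref{positive}.
\end{remark}

\end{document}
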